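# One-dimensional symmetry of Néel walls in thin ferromagnetic films for every value of the exchange parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the confined model for Néel walls without assuming that the magnetisation depends on one variable only. The energy consists of an exchange term of strength $\epsilon$ and a nonlocal stray field term, and it is defined for $\mathbb S^1$-valued maps on a periodic strip. The straight wall is known to be optimal to leading order as $\epsilon\searrow0$. We prove that it is the exact global minimiser for every $\epsilon>0$, every period, and every wall angle up to and including $180^\circ$. It is unique, apart from a reflection in the case of $180^\circ$, and the excess energy controls the $H^1$-distance from it.

The proof involves no small parameter. It combines a foliation of the strip by closed orbits of rotated copies of the magnetisation with new monotonicity properties of the one-dimensional profile.

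## 1 Introduction

### 1.1 Background

A Néel wall is a layer in a soft ferromagnetic film across which the magnetisation turns within the plane of the film. Its mathematical theory is mostly one-dimensional. This applies to the results on its logarithmic tails [14], on uniqueness and stability [1, 2, 3, 16], and on the renormalised energy of Ignat and Moser [10, 11]. The last two papers take straight, one-dimensional walls as a hypothesis of the model.

It is not obvious that minimisers satisfy this hypothesis. The stray field is generated by $\partial_1m_1+\partial_2m_2$, and a variation along the wall can make the two terms cancel. There is no comparison principle, and averaging along the wall destroys the constraint $|m|=1$. We show that for a single confined wall, the hypothesis is nevertheless exactly true.

### 1.2 The confined problem in two dimensions

Fix $\epsilon>0$, a period $L>0$, and an angle $\alpha\in(0,\frac\pi2]$. Let $\mathbb T=\mathbb R/L\mathbb Z$ and $\Omega=(-1,1)\times\mathbb T$. We write $\mathcal M$ for the set of all $m\in H^1(\Omega;\mathbb S^1)$ with
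$$m=(\cos\alpha,\pm\sin\alpha)\quad\text{for }x_1=\pm1,$$
extended by these values to $\mathbb R\times\mathbb T$. The wall angle is thus $2\alpha$. The energy is
$$E_\epsilon(m)=\frac\epsilon2\int_\Omega|\nabla m|^2\,dx+\frac12\|\operatorname{div}m\|^2_{\dot H^{-1/2}(\mathbb R\times\mathbb T)}.\tag{1}$$
If $m$ depends on $x_1$ only, then $E_\epsilon(m)/L$ is the confined energy of [10, 11]. Every $m\in\mathcal M$ has a lifting $\phi\in H^1(\Omega)$ with $m=(\cos\phi,\sin\phi)$.

**Theorem 1 (Symmetry and stability).** *For all $\epsilon>0$ and $\alpha\in(0,\frac\pi2]$, there exist an odd, increasing function $\phi_*\colon[-1,1]\to[-\alpha,\alpha]$ and a constant $c_0>0$ such that the following holds for every $L>0$.*

1. *The map $m_*(x)=(\cos\phi_*(x_1),\sin\phi_*(x_1))$ minimises $E_\epsilon$ in $\mathcal M$.*
2. *If $\alpha<\frac\pi2$, there is no other minimiser. If $\alpha=\frac\pi2$, the only other one is $(-m_{*1},m_{*2})$.*
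3. *If $m\in\mathcal M$ has a lifting with $\phi=\pm\alpha$ for $x_1=\pm1$, then*
$$E_\epsilon(m)\ge E_\epsilon(m_*)+c_0\int_\Omega|\nabla(\phi-\phi_*)|^2\,dx.$$

In particular, the renormalised energy of a single wall is also that of the two-dimensional problem. Let $\delta=\epsilon\log\frac1\epsilon$ and $\gamma=1-\cos\alpha$, and let $e(1)$ be the core energy from [10].

**Corollary 2 (Renormalised energy).** *As $\epsilon\searrow0$, uniformly in $L$,*
$$\frac1L\min_{\mathcal M}E_\epsilon=\frac{\pi\gamma^2}{2\log\frac1\delta}+\frac{e(1)-\frac\pi2\gamma^2\log2}{(\log\delta)^2}+o\left(\frac1{(\log\delta)^2}\right).$$

We make no claim about symmetry for a prescribed higher winding number, or for the unconfined model with anisotropy.

### 1.3 Comparison with earlier work

The problem above is the one studied by DeSimone, Knüpfer, and Otto [6]. They proved that the minimal energies in one and in two dimensions agree to leading order as $\epsilon\searrow0$. Ignat and Otto [12] showed that asymptotic minimisers converge to a straight wall, and Côte, Ignat, and Miot [4] extended this to $\mathbb S^2$-valued maps. These results do not identify the minimiser for any fixed $\epsilon$. Exact symmetry is known for some other thin-film walls, namely edge walls in exchange-biased films [13] and transverse walls in a model with a local energy [15].

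The idea of testing the stray field against a closed orbit of $m^\perp$ comes from [6]. One orbit captures the leading order. For an exact inequality we use one orbit for every angle, obtained from Duff's theory of rotated vector fields [7]. These orbits foliate the strip, and the exchange energy splits orthogonally along the foliation. An identity of a similar kind, in a different setting, is due to Viklund and Wang [17]. We then bound the nonlocal term by a local one, slicing it along lines in the spirit of [5, 8].

This reduces Theorem 1 to the positivity of a line tension attached to each leaf. The positivity is an inequality for the one-dimensional profile, and we prove it first, in Section 2. The two-dimensional arguments follow in Section 3.

### 1.4 Representations of the stray field energy

For a function $U$ on $\mathbb R\times\mathbb T$, we have
$$\|U\|_{\dot H^{1/2}}^2=\frac1{4\pi}\int_{\mathbb R^2}\int_{\mathbb R\times\mathbb T}\frac{(U(x+z)-U(x))^2}{|z|^3}\,dx\,dz,$$
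and by duality,
$$\frac12\|\operatorname{div}m\|_{\dot H^{-1/2}}^2\ge-\int U\operatorname{div}m\,dx-\frac12\|U\|^2_{\dot H^{1/2}}.\tag{2}$$
On the real line we use the Hilbert transform and the half-Laplacian,
$$\mathcal Tg(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{g(a)}{x-a}\,da,\qquad\Lambda g(x)=\mathcal Tg'(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{g(x)-g(a)}{(x-a)^2}\,da.$$
The function $g+i\mathcal Tg$ extends holomorphically to the upper half-plane. There, $\sqrt{b^2-w^2}$ denotes the branch that is positive on $(-b,b)$. It equals $\mp i\sqrt{x^2-b^2}$ for $\pm x>b$.

## 2 Analysis of the one-dimensional profile

In this section, $x$ is a real variable.

### 2.1 Construction

Given an odd function $\phi_*$ with $\phi_*(\pm1)=\pm\alpha$, set $f=\cos\phi_*$, extended by $\cos\alpha$. Let $\sigma=-f'$ and $H=\Lambda f$. Then $\mathcal TH=\sigma$, and $\Phi=H+i\sigma$ has the holomorphic extension
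$$\Phi(w)=\frac1\pi\int_0^1\frac{2a\,\sigma(a)}{a^2-w^2}\,da.\tag{3}$$
It is convenient to write $t=1/\epsilon$ and to allow $t=0$.

**Lemma 3.** *For every $t\ge0$ there is an odd function $\phi_*\in H^2(-1,1)\cap C^\infty(-1,1)$ with $\phi_*(\pm1)=\pm\alpha$ and $\phi_*'>0$ in $[-1,1]$, such that*
$$\phi_*''=-tH\sin\phi_*.\tag{4}$$
*As a function of $t$, it is locally bounded in $H^2$ and continuous in $C^1([-1,1])\cap C^\infty_{\rm loc}(-1,1)$.*

*Proof.* Minimise $\int(\phi')^2+t\|\cos\phi-\cos\alpha\|^2_{\dot H^{1/2}}$ among odd functions with these boundary values. Replacing $\phi$ in $(0,1)$ by $\min\{\arccos(\cos\phi),\alpha\}$ increases neither term. So there is a minimiser with values in $[0,\alpha]$ on $(0,1)$.

It is unique in this class. For $t=0$ it is linear. For $t>0$ the functional is strictly convex in $f$, because $(f')^2/(1-f^2)$ is convex in $(f,f')$; compare [1].

The minimiser satisfies (4). Since $H\in L^2$, we obtain the $H^2$-bound, and interior smoothness follows by bootstrapping. Uniqueness gives the continuity in $t$.

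For the monotonicity, it is now enough to show that $\phi_*'\ge0$ implies $\phi_*'>0$ in $[-1,1]$ when $t>0$. We exclude the three possible positions of a zero.

- If $\phi_*'(0)=0$, then $\phi_*\equiv0$ by uniqueness for the differential equation (4), which is impossible.
- If $\phi_*'(x)=0$ for some $x\in(0,1)$, then $\phi_*''(x)=0\le\phi_*'''(x)$. So $H(x)=0$ and $H'(x)\le0$. But $\sigma\ge0$ has a double zero at $x$, and differentiating (3) gives $H'(x)>0$.
- If $\phi_*'(1)=0$, then $H$ is continuous at $1$, and $H(1)<0$ by (3). Then $\phi_*''>0$ near $1$, which forces $\phi_*'<0$ there. ∎

With $S=f(\phi_*')^2$ and $c=t\sin^2\phi_*$, equation (4) gives
$$\sigma'=S-cH\quad\text{in }(-1,1).\tag{5}$$

### 2.2 The stray field changes sign once

**Proposition 4.** *We have $(H/\sigma)'<0$ in $(0,1)$.*

*Proof.* Let $\omega=\arg\Phi\in(0,\pi)$, so that $H/\sigma=\cot\omega$. We show by continuity in $t$ that $\omega'>0$ in $(0,1)$.

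*Step 1: the case $t=0$.* Here $\sigma=\alpha\sin\alpha x$, and a computation gives
$$\pi\Big(\frac H\sigma\Big)'=-\frac{\alpha}{\sin^2\alpha x}\int_{-1-x}^{1-x}\frac{\sin\alpha s}{s}\,ds-\frac{2x\sin\alpha}{(1-x^2)\sin\alpha x}<0.$$

*Step 2: the end points.* We claim that $\omega'>0$ near $0$ and near $1$, locally uniformly in $t$. At $0$, we have $H(0)>0$ and $\omega'(0)=\phi_*'(0)^2/H(0)>0$.

Near $1$, let $\eta=1-x$ and extend $\sigma'|_{(-1,1)}$ by $0$. Then
$$H'=-\frac{2x\,\sigma(1)}{\pi(1-x^2)}-\mathcal T\sigma'.$$
As $\sigma'\in L^2$, the $L^2$-norm of $H'$ in $(x-\frac\eta2,x+\frac\eta2)$ is at most $C\eta^{-1/2}$. By (5), the same holds for $\sigma''$. Splitting the singular integral into this interval and its complement, we find $|\mathcal T\sigma'(x)|\le C\eta^{-1/2}$.

Moreover, $|H|+|\sigma'|\le C|\log\eta|$, since $\sigma$ is Hölder continuous in $[-1,1]$. Hence $H'\sigma-H\sigma'<0$ for small $\eta$.

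*Step 3: no degeneration in the interior.* It remains to exclude that $\omega'\ge0$ in $(0,1)$ and $\omega'(x)=0$ at some $x\in(0,1)$. In that case $\omega''(x)=0$ as well.

Regard $\Phi$ as a function of $\zeta=w^2$. By (3), it maps the upper half-plane to itself, with argument $0$ on $(-\infty,0)$ and $\pi$ on $(1,\infty)$. The Herglotz representation of $\log\Phi$ therefore gives
$$\frac{d}{d\zeta}\log\Phi=\int_0^1\frac{d\varpi(s)}{s-\zeta},$$
where $d\varpi(s)=\frac1\pi\,d\omega(\sqrt s)$ is a probability measure. Its density has a double zero at $x^2$, so the integrals $I_n=\int(s-x^2)^{-n}\,d\varpi(s)$ converge for $n=1,2$. As $\sigma=|\Phi|\sin\omega$, we have at the point $x$
$$(\log\sigma)'=2xI_1,\qquad(\log\sigma)''=2I_1+4x^2I_2.$$

On the other hand, $(\log\sigma)'=p+q$, where
$$p=\phi_*'\cot\phi_*>0,\qquad q=\phi_*''/\phi_*'=-c\cot\omega.$$
We compute $p'\le pq-p^2$, and $q'=2pq$ at $x$. Thus
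$$2I_1+4x^2I_2\le3pq-p^2.\tag{6}$$

If $I_1\ge0$, then the left-hand side is at least $4x^2I_1^2=(p+q)^2$. This gives $2p^2-pq+q^2\le0$, which is impossible.

If $I_1<0$, then $q<0$, and the right-hand side of (6) is negative. But the left-hand side is positive, because $I_1+x^2I_2=\int s(s-x^2)^{-2}\,d\varpi\ge0$. ∎

### 2.3 A splitting of the profile

From now on, $\epsilon>0$ is fixed. We have $H(0)>0$, while $H\to-\infty$ at $\pm1$ and $H<0$ for $|x|>1$. By Proposition 4, there is a number $x_0\in(0,1)$ such that $H>0$ for $|x|<x_0$ and $H<0$ for $|x|>x_0$.

Write $H=H_+-H_-$ with $H_\pm=\max\{\pm H,0\}$. As $\Phi=O(|w|^{-2})$, we may set
$$\mu=\frac1\pi\int H_+=\frac1\pi\int H_-.$$
Let $\phi_-$ be the odd function that vanishes in $[-x_0,x_0]$ and solves $\epsilon\phi_-''=H_-\sin\phi_*$ in $(-1,1)$. Define
$$\phi_+=\phi_*-\phi_-,\qquad v=\phi_+',\qquad v_1=\phi_*'(x_0),\qquad\alpha_\pm=\phi_\pm(1).$$
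Then $\epsilon v'=-H_+\sin\phi_*$. Hence $v\ge v_1>0$, with equality for $|x|\ge x_0$. Also $\phi_-'\ge0$.

Finally, let $\sigma_+=\mathcal TH_+$ and $G=v\sin\phi_*-\sigma_+$. In $(-x_0,x_0)$ we have
$$G(x)=\sigma(x)-\sigma_+(x)=\frac1\pi\int H_-(a)\frac{x}{a^2-x^2}\,da.\tag{7}$$
So in $(0,x_0)$, the function $G$ is positive and convex, and $G/x$ is increasing. As $\phi_*$ is concave there, $\sigma/x$ is decreasing, and therefore so is $\sigma_+/x$.

**Lemma 5.** *The function $H$ is nonincreasing in $(0,x_0)$.*

*Proof.* We have $H'(0)=0$ and $H'(x_0)<0$. If the statement fails, then the odd function $H_+'$ attains a positive maximum over $(0,\infty)$ at some $y\in(0,x_0)$. Then $\sigma_+''(y)=\Lambda H_+'(y)>0$. But (5) and (7) give
$$\sigma_+''=S'-c'H-cH'-G''.$$
This is negative at $y$, because $f$ and $\phi_*'$ decrease and $c$ increases in $(0,x_0)$. ∎

Thus $H_+$ is a superposition of step functions. There is a probability measure $\nu$ on $(0,x_0]$ such that, for $b>0$,
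$$H_+=\pi\mu\int\frac{1_{(-u,u)}}{2u}\,d\nu(u),\qquad\sigma_+=\mu\int\sigma_u\,d\nu(u),\qquad\sigma_u(b)=\frac1{2u}\log\frac{u+b}{|u-b|}.\tag{8}$$
Note that $\sigma_u>0$, and that $\sigma_u(b)\ge1/b$ for $b>u$.

**Lemma 6.** *We have $G'\ge\mu/2$ in $(-1,1)$, and $0.398\le x_0\le0.91$, and $\alpha_-\le0.73$.*

*Proof.* We apply Cauchy's theorem to $\Phi$ with three different multipliers.

*Step 1: the bound for $G'$.* Let $\varphi(w)=(1-\sqrt{1-w^2})/w^2$. This function is real on $[-1,1]$, and $\sigma$ vanishes elsewhere. So $\int H\operatorname{Re}\varphi=\operatorname{Re}\int\Phi\varphi=0$.

We have $\operatorname{Re}\varphi\ge\frac12$ in $[-1,1]$ and $\operatorname{Re}\varphi(a)\le a^{-2}$ everywhere. Hence
$$G'(0)=\frac1\pi\int\frac{H_-(a)}{a^2}\,da\ge\frac\mu2.$$
By convexity, $G'\ge\mu/2$ in $[0,x_0)$. In $(x_0,1)$, we have $G'\ge-\sigma_+'\ge\mu/x^2$.

*Step 2: the lower bound for $x_0$ and the bound for $\alpha_-$.* The multiplier $(x_0^2-w^2)^{-1/2}$ gives
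$$\int_{x_0}^1\frac{\sigma(a)\,da}{\sqrt{a^2-x_0^2}}=\frac12\int\frac{H_+(a)\,da}{\sqrt{x_0^2-a^2}}\le\frac12\int\frac{x_0H_+(a)}{x_0^2-a^2}\,da=\frac\pi2\sigma_+(x_0)\le\frac\pi2\sigma(x_0).$$
As $\sigma$ increases in $(x_0,1)$, it follows that $x_0\ge1/\cosh\frac\pi2>0.398$. It also follows that
$$(\alpha-\phi_*(x_0))\sin\phi_*(x_0)\le\int_{x_0}^1\sigma\le\frac\pi2\sqrt{1-x_0^2}\;v_1\sin\phi_*(x_0).$$
Therefore,
$$\alpha_-=\alpha-\phi_*(x_0)-(1-x_0)v_1\le\Big(\sqrt{1+\pi^2/4}-1\Big)v_1\le0.863\,\alpha_+.$$
Since $\alpha_++\alpha_-\le\frac\pi2$, we obtain $\alpha_-\le0.73$.

*Step 3: the upper bound for $x_0$.* We use the variable $\zeta=w^2$ and the multiplier $\varphi=(1-\zeta)^{1/2}(x_0^2-\zeta)^{-3/2}$.

The product $\Phi\varphi$ is real on $\mathbb R\setminus[0,1]$ and decays like $|\zeta|^{-2}$. On $(x_0^2,1)$, its imaginary part is $-H|\varphi|\ge0$. Hence the Hadamard finite part of $\int_0^{x_0^2}\sigma\varphi\,d\zeta$ is nonpositive.

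In this interval, $\sigma\ge\sigma(x_0)\sqrt\zeta/x_0$, with equality at the right end. Integrating by parts, we obtain
$$0\ge\mathrm{f.p.}\!\int_0^{x_0^2}\frac{\sqrt{\zeta(1-\zeta)}}{(x_0^2-\zeta)^{3/2}}\,d\zeta=2\big(\mathsf K(x_0)-2\mathsf E(x_0)\big),$$
where $\mathsf K$ and $\mathsf E$ are the complete elliptic integrals. The function $\mathsf K-2\mathsf E$ is increasing, and its zero is the modulus $0.9089\ldots$ of Euler's figure-eight elastica. ∎

### 2.4 A decay estimate

We set $x_*=0.119$, so that $x_*\le0.3\,x_0$. Define
$$\kappa(y)=\int_y^\infty H_+\sigma_+.$$
This is an even function. We also need two local versions of $\mu$:
$$\mu_0(b)=\frac1\pi\int_{-b}^bH_+,\qquad\mu_1(b)=\frac1\pi\int H_+(a)\Big(1-\sqrt{(1-b^2/a^2)_+}\Big)\,da.$$
Both are nondecreasing, and $\mu_0\le\mu_1$.

**Lemma 7 (Decay).** *If $0\le y\le y_1\le x_*$, then $\kappa(y)-\kappa(y_1)\le\mu_1(y_1)H(y)$.*

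*Proof.*

*Step 1: two inequalities.* Let $\Phi_+=H_++i\sigma_+$, let $\tau_0=\phi_*'(0)^2$, and let $0<b<x_0$. Recall that $\sigma_+/x$ decreases in $(0,x_0)$ and is at most $\tau_0$ there.

The function $\Phi_+\sqrt{b^2-w^2}$ tends to $\mu$ at infinity. Cauchy's formula for its value at $0$ gives
$$bH(0)=\mu_1(b)+\frac2\pi\int_0^b\frac{\sigma_+}{x}\sqrt{b^2-x^2}\,dx\le\mu_1(b)+\frac{\tau_0b^2}2.\tag{9}$$
Next, the integral of $\Phi_+(1+iw/\sqrt{b^2-w^2})$ over $\mathbb R$ vanishes, and the real part of the integrand is nonpositive outside $(-b,b)$. Hence $\int_{-b}^bx\sigma_+(b^2-x^2)^{-1/2}\,dx\le\pi\mu_0(b)$. This implies
$$b\,\sigma_+(b)\le2\mu_0(b).\tag{10}$$

If $y_1\le H(0)/\tau_0$, then (9) gives $\mu_1(y_1)\ge\tau_0y_1^2/2\ge\int_0^{y_1}\sigma_+$, and the claim follows from Lemma 5. Otherwise we use (9) with $b=H(0)/\tau_0$. We may thus assume that
$$H(0)^2\le2\tau_0\,\mu_1(y_1).\tag{11}$$

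*Step 2: a touching point.* Let $k=(\kappa-\kappa(y_1))_+$. Let $\rho$ be the minimum of $H/k$ in $[0,y_1)$, attained at $y$. We suppose that $\rho\,\mu_1(y_1)<1$ and derive a contradiction.

The function $Z=H_+-\rho k$ is nonnegative and vanishes at $y$. Taking real and imaginary parts of $\Phi_+^2$, we find $\Lambda\kappa=\frac12(H_+^2-\sigma_+^2)$. Moreover, $\Lambda k(y)\le\Lambda\kappa(y)$.

With $K=\frac\epsilon2v^2$, we have $K'=-H\sigma$ in $(0,x_0)$, so $k\le K$. At the point $y$, therefore, $cH=\rho ck\le\frac\rho2\sigma^2$. Inserting $\Lambda H_+=S-cH-G'$ into $\Lambda Z$, we obtain at $y$
$$\frac1\pi\int\frac{Z(a)}{(y-a)^2}\,da+S\le\frac\rho2H^2+G'+\rho\sigma_+G+\frac\rho2G^2.\tag{12}$$

*Step 3: the term $S$.* In $(0,y_1)$ we have
$$k'=\frac{H\sigma_+}\sigma f'=\frac{\sigma_+}\sigma K'.$$
Both coefficients are nonincreasing, and $k(y_1)=0$. Hence $k/f$ and $k/K$ are nonincreasing. As $H(y)=\rho k(y)$ and $H(0)\ge\rho k(0)$, it follows that $H^2/(fK)\le H(0)^2/K(0)$ at $y$. That is, $H^2\le H(0)^2S/\tau_0$. By (11), we conclude that $\frac\rho2H^2\le S$.

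*Step 4: the remaining terms.* Write $H_+=H^{\rm in}+H^{\rm out}$, where $H^{\rm in}$ is the restriction to $(-y_1,y_1)$. In this interval, $a\,\mathcal TH^{\rm out}(a)\le0$. Therefore
$$\int k=\int aH^{\rm in}\sigma_+\,da\le\int aH^{\rm in}\,\mathcal TH^{\rm in}\,da=\frac\pi2\mu_0(y_1)^2.$$
Thus $\frac1\pi\int_{-y_1}^{y_1}Z\ge\frac12\mu_0(y_1)$.

The even part of $a\mapsto(y-a)^{-2}$ is at least $1/\max\{y_1^2,a^2\}$. Using (8) and $y_1\le0.3x_0$, we find
$$\frac1\pi\int\frac{Z(a)}{(y-a)^2}\,da\ge\frac{\mu_0(y_1)}{2y_1^2}+\frac1\pi\int\frac{H^{\rm out}(a)}{a^2}\,da\ge\mu\min_{y_1\le u\le x_0}\frac1u\Big(\frac3{2y_1}-\frac1u\Big)\ge\frac{4\mu}{x_0^2}.$$
For the last inequality it suffices to check $u=y_1$ and $u=x_0$, by concavity in $1/u$.

On the other hand, (7) gives
$$G(y)\le\frac{\mu y}{x_0^2-y^2},\qquad G'(y)\le\frac{\mu(x_0^2+y^2)}{(x_0^2-y^2)^2}.$$
We combine these with (10) and with $1/\rho\ge\mu_0(y_1)\ge\mu y_1/x_0$. The result is
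$$G'+\rho\sigma_+G+\frac\rho2G^2\le\frac\mu{x_0^2}\Big(\frac{1.09}{0.91^2}+\frac2{0.91}+\frac{0.15}{0.91^2}\Big)<\frac{3.7\,\mu}{x_0^2}.$$
Together with Step 3, this contradicts (12). ∎

### 2.5 Positivity of the line tension

Let $r=\sqrt2\,e^{-2}=0.1913\ldots$. For $y\in[-1,1]$, define
$$g(y)=\cos(\phi_+(|y|)+\alpha_-),\qquad\lambda(y)=\frac1\pi\iint_{a<y<b}\frac{H_+(a)H_+(b)}{b-a}\log\frac r{b-a}\,da\,db.$$
In Section 3, lengthening the leaf with label $y$ increases the linear term in (2) at a rate of at least $H_+g$. The function $\lambda$ bounds the competing effect of the other terms.

**Proposition 8 (Line tension).** *We have $\lambda\le H_+g$ in $[-1,1]$.*

*Proof.* We may assume that $0\le y<x_0$. Define
$$P_u(y)=\frac1{2u}\int_{-u}^u\log\frac1{|y-a|}\,da,\qquad\tilde P_u(y)=\frac1{2u}\int_{-u}^u\log\frac1{\max\{y,|a|\}}\,da.$$
Then $P_u'=-\sigma_u$ and $P_u\ge\tilde P_u$. A series expansion gives $P_u(1)\le(1-\log2)u^2$.

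Since $\phi_*\le\phi_++\alpha_-\le\alpha\le\frac\pi2$ in $(0,1)$, we have $g(y)\ge\int_y^1v\sin\phi_*=\int_y^1(\sigma_++G)$. By Lemma 6,
$$g(y)\ge\mu\int\Big(P_u(y)-P_u(1)+\frac{1-y^2}4\Big)\,d\nu(u).\tag{13}$$

*Case A: $y\ge x_*$.* By Lemma 5,
$$\lambda(y)\le\frac{H(y)}\pi\int_{-\infty}^yH_+(a)\,\frac12\log_+^2\frac r{y-a}\,da\le H(y)\,\mu\int\frac r{2\max\{u,y\}}\,d\nu(u).$$
For $u\ge y$, the second step uses $\int_0^r\frac12\log^2\frac rs\,ds=r$. For $u<y$, it also uses that the average of a convex function over $(-u,u)$ increases with $u$.

Let $z=\max\{u,y\}\in[x_*,0.91]$. The integrand in (13) is at least $\log\frac1z+\frac14(1-z^2)$. So it suffices to show that
$$\frac r2\le z\log\frac1z+\frac z4(1-z^2).$$
The right-hand side is concave and exceeds $0.12$ at both end points.

*Case B: $y<x_*$.* By antisymmetry,
$$\lambda(y)=\int_y^{x_0}H(b)\,\frac1\pi\,\mathrm{p.v.}\!\int H_+(a)\frac{\log(r/|b-a|)}{b-a}\,da\,db.$$
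Using (8), we can compute the inner integral, which gives
$$\lambda(y)=\mu\int\!\!\int_y^{x_0}H(b)\,\sigma_u(b)\log\frac r{\sqrt{|u^2-b^2|}}\,db\,d\nu(u).$$
Set $\ell(b)=\log\frac rb$ for $b<x_*$ and $\ell(b)=0$ otherwise, and let
$$R_u=\int_0^\infty\sigma_u(b)\Big(\log\frac r{\sqrt{|u^2-b^2|}}-\ell(b)\Big)_+db.$$
Then $\lambda(y)\le\int_y^{x_*}H\sigma_+\ell+H(y)\mu\int R_u\,d\nu$.

We write $\ell(b)=\int_b^{x_*}\frac{ds}s+\log\frac r{x_*}$ and apply Lemma 7. This gives
$$\int_y^{x_*}H\sigma_+\ell\le H(y)\int_y^r\mu_1(s)\frac{ds}s\le H(y)\,\mu\int\big(\tilde P_u(y)-\tilde P_u(r)+1-\log2\big)\,d\nu(u),$$
because $\int_0^\infty(\mu_1-\mu_0)\frac{ds}s=(1-\log2)\mu$. In view of (13), it remains to prove that for $0<u\le1$,
$$0.307+R_u\le\tilde P_u(r)-0.307\,u^2+0.246.\tag{14}$$

*Case B.1: $u\ge r$.* We use the identity
$$\sigma_u(b)\log\frac s{\sqrt{|u^2-b^2|}}=\frac1{4u}\Big(\log^2\frac s{|u-b|}-\log^2\frac s{u+b}\Big).\tag{15}$$
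With $s=r$, it gives $R_u\le\frac1{4u}\int\log_+^2\frac r{|u-b|}\,db\le r/u$.

As $\tilde P_u(r)=\log\frac1u+1-\frac ru$, inequality (14) follows from $2r\le u\log\frac1u+0.632\,u$. This holds at $u=r$ and at $u=1$, and hence in between by concavity.

*Case B.2: $u<r$.* Now the right-hand side of (14) exceeds $1.88$. We estimate
$$R_u\le\int_0^\infty\sigma_u(b)\log_+\frac b{\sqrt{|u^2-b^2|}}\,db+\int_{x_*}^r\sigma_u(b)\log\frac rb\,db.$$

The first integral is independent of $u$. By (15) with $s=b$ and the inequality $\log\frac{1+b}b\ge\frac2{2b+1}$, it is at most
$$\frac14\int_{1/2}^\infty\log^2\frac b{|1-b|}\,db-\int_{1/\sqrt2}^\infty\frac{db}{(2b+1)^2}=\frac{\pi^2}8-\frac{\sqrt2-1}2<1.03.$$

For the second, note that $\sigma_u-1/b$ changes sign once, at a point of $(0,u)$. Since $P_1(s)\le1-s^2/2$ in $[0,1]$,
$$\int_0^\infty\Big(\sigma_u-\frac1b\Big)_+db=\max_{0<s\le1}\big(P_1(s)+\log s\big)\le\frac12.$$
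So the second integral is at most $\frac12\log^2\frac r{x_*}+\frac12\log\frac r{x_*}<0.36$.

The left-hand side of (14) is thus less than $1.70$. ∎

## 3 Analysis for the two-dimensional problem

### 3.1 A foliation by closed orbits

We identify $\mathbb R^2$ with $\mathbb C$.

**Lemma 9 (Foliation).** *Let $\psi\in C^\infty(\mathbb R\times\mathbb T)$ be constant in neighbourhoods of $\{x_1\le-1\}$ and $\{x_1\ge1\}$, with values $\psi^-\le-\alpha_+$ and $\psi^+\ge\alpha_+$, respectively. Then there is a Lipschitz function $\vartheta\colon\mathbb R\times\mathbb T\to[-\alpha_+,\alpha_+]$, equal to $\pm\alpha_+$ for $\pm x_1\ge1$, such that $\beta=\psi-\vartheta$ satisfies*
$$\nabla\vartheta=|\nabla\vartheta|\,e^{i\beta}\quad\text{a.e.},\qquad\int_\Omega|\nabla\psi|^2=\int_\Omega|\nabla\vartheta|^2+\int_\Omega|\nabla\beta|^2.$$

*Proof.* For $\tau\in\mathbb R$, consider the vector field $X_\tau=ie^{i(\psi-\tau)}$. It has no zeros, so each of its closed orbits goes around the cylinder. We call these orbits leaves.

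*Step 1: local structure.* Let $\Gamma$ be a leaf, and parametrise a short transversal by $s$, increasing to the right of the flow. Increasing $\tau$ turns the field to the right, so the return map satisfies $\partial_\tau\Pi(s,\tau)>0$. By the implicit function theorem, the leaves near $\Gamma$ form a smooth family, with one leaf through each point $s$ and with $\tau=\tau(s)$.

The normal velocity $\xi$ of this family is a periodic solution of a linear equation $\dot\xi=A\xi+\tau'(s)$ along the leaf, and it is positive on the transversal. If $\tau'(s)=0$, then it has no zeros. Otherwise it would cross every zero in the same direction, which periodicity excludes. So $\xi>0$, and the leaves foliate a neighbourhood of $\Gamma$.

*Step 2: continuation.* We start with the vertical leaves on the left, where $\tau=\psi^-$, and continue the family to the right as far as possible. A leaf that meets $\{x_1\ge1\}$ is vertical, as can be seen at its rightmost point.

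Suppose that no such leaf is reached. Choose leaves $\Gamma_n$ that exhaust the family, such that $\tau_n\to\tau$ modulo $2\pi$. The boundary of the region covered is compact and invariant under $X_\tau$. By the Poincaré–Bendixson theorem, it contains a leaf $\Gamma$.

The curves $\Gamma_n$ accumulate on $\Gamma$, and a closed orbit meets a transversal at most once. So for large $n$ they belong to the local family of $\Gamma$. The foliation therefore extends beyond $\Gamma$, a contradiction.

We obtain a smooth function $s$ without critical points whose level sets are leaves, and a smooth function $\tau(s)$. With $\beta_0=\psi-\tau(s)$, they satisfy $\nabla s=|\nabla s|e^{i\beta_0}$. On the left, $\beta_0=0$.

The same is true on the right, by Hopf's secant argument [9]. Indeed, lift a leaf to $\mathbb R^2$. The argument of its secants has a continuous branch that reduces to $\beta_0+\frac\pi2$ when the two end points merge. For points one period apart, its value lies in $\frac\pi2+2\pi\mathbb Z$ and depends continuously on the leaf. So it equals $\frac\pi2$, and on a vertical leaf this means that $\beta_0=0$. Thus $\tau$ runs from $\psi^-$ to $\psi^+$.

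*Step 3: orthogonality.* The identity $\operatorname{curl}\nabla s=0$ says that the normal derivative of $\beta_0$ equals the tangential derivative of $\log|\nabla s|$. Its integral over each leaf vanishes. By the coarea formula, $\nabla\beta_0$ is orthogonal in $L^2$ to the gradient of every Lipschitz function of $s$.

Let $\vartheta$ be the running maximum $\max_{s'\le s}\tau(s')$, truncated to $[-\alpha_+,\alpha_+]$. At almost every point where $\nabla\vartheta\ne0$, we have $\vartheta=\tau$ and $\nabla\vartheta=\nabla\tau$. As $\beta=\beta_0+(\tau-\vartheta)$, both identities follow. ∎

### 3.2 Energy estimates

We need to treat all homotopy classes in $\mathcal M$. Every $m\in\mathcal M$ has a lifting that runs from $-\alpha$ to $\alpha+2\pi n$ for some $n\in\mathbb Z$. If $n<0$, we replace $m$ by $(-m_1,m_2)(x_1,-x_2)$, which has the same energy. It therefore suffices to consider liftings with
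$$\phi(-1,\cdot)=-\alpha',\qquad\phi(1,\cdot)=\alpha'+2\pi n,\qquad\alpha'\in\{\alpha,\pi-\alpha\},\quad n\ge0.\tag{16}$$
We write $\Delta=\alpha'-\alpha\ge0$.

Suppose that $\psi=\phi-\phi_-(x_1)$ is smooth, and constant near each component of $\partial\Omega$. We extend it by these constants, apply Lemma 9, and set $Y=\phi_+^{-1}(\vartheta)$. Then $Y$ is a Lipschitz function with values in $[-1,1]$, and
$$\phi=\phi_+(Y)+\phi_-(x_1)+\beta,\qquad\nabla Y=p\,e^{i\beta},\qquad p=|\nabla Y|.$$
The map $m_*$ corresponds to $Y=x_1$ and $\beta=0$ in $\Omega$.

**Proposition 10 (Lower energy bound).** *In this situation,*
$$E_\epsilon(m)-E_\epsilon(m_*)\ge\frac\epsilon{30}\int_\Omega|\nabla\beta|^2+\frac{\epsilon v_1^2}2\int_\Omega|\nabla Y-e_1|^2.$$

*Proof.* We write $[\![\,\cdot\,]\!]$ for the value of an expression at $m$ minus its value at $m_*$. We will use repeatedly that $[\![\int_\Omega\varphi(Y)\partial_1Y]\!]=0$ for any bounded function $\varphi$.

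*Step 1: duality.* Let $F(y)=\int_0^yH_+$ and $V=F(Y)$. We use (2) with
$$U=V-\int_0^{x_1}H_-.$$
For $m_*$, this function satisfies $\partial_1U=H$, and (2) is an equality. In general,
$$-\int U\operatorname{div}m=\int_\Omega\nabla U\cdot(m-e_1\cos\alpha').$$
Here $\int_\Omega\partial_1U=L\int_{-1}^1H>0$ and $\cos\alpha'\le\cos\alpha$. Hence
$$[\![E_\epsilon]\!]\ge\Big[\!\!\Big[\int_\Omega\Big(\frac\epsilon2|\nabla\phi|^2-H_-\cos\phi\Big)\Big]\!\!\Big]+\Big[\!\!\Big[\int_\Omega H_+(Y)\,\nabla Y\cdot m\Big]\!\!\Big]-\frac12[\![\,\|U\|^2_{\dot H^{1/2}}]\!].\tag{17}$$

*Step 2: the exchange energy.* Recall that $K=\frac\epsilon2v^2$. We expand $|\nabla\phi|^2=|\nabla\psi|^2+2\phi_-'\partial_1\phi-(\phi_-')^2$, apply Lemma 9, and integrate by parts in $x_1$. The first bracket in (17) becomes
$$\Big[\!\!\Big[\int_\Omega K(Y)p^2\Big]\!\!\Big]+\frac\epsilon2\int_\Omega|\nabla\beta|^2-\int_\Omega H_-B.$$
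For $x_1>0$, with $s=\phi-2\pi n$, the function $B$ is given by
$$B=\cos s-\cos\phi_*+(s-\phi_*-\Delta)\sin\phi_*.$$
The half $x_1<0$ is symmetric, with $n$ replaced by $0$. With $\xi=s-\alpha'$, we claim that
$$B\le\frac2\pi\,\xi_+^2\sin\phi_*.$$
There are three cases.

- If $s\le\frac\pi2$, then $B\le0$. This is because the tangent to the cosine at $\phi_*$ lies above its graph on $(-\infty,\frac\pi2]$.
- If $u=s-\frac\pi2\in[0,\pi]$, then $B\le(u-\sin u-\Delta)\sin\phi_*$. As $u\le\xi+\Delta/2$, the first factor is at most $\xi-\sin\xi\le\frac2\pi\xi_+^2$.
- If $s\ge\frac{3\pi}2$, then $B\le(s-\Delta)\sin\phi_*=(\xi+\alpha)\sin\phi_*$. Here $\xi\ge\frac\pi2+\alpha$, so $\xi+\alpha\le2\xi-\frac\pi2\le\frac2\pi\xi^2$.

Since $\phi_+(Y)+\phi_-\le\alpha$, we have $\xi\le\beta(x)-\beta(1,x_2)$. Therefore $\xi_+^2\le(1-x_1)\int_0^1(\partial_1\beta)^2\,dx_1$. Moreover,
$$\int_0^1(1-x_1)H_-\sin\phi_*\,dx_1=\epsilon\alpha_-.$$
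Thus $\int_\Omega H_-B\le\frac2\pi\epsilon\alpha_-\int_\Omega|\nabla\beta|^2$. By Lemma 6, the first bracket in (17) is at least
$$\Big[\!\!\Big[\int_\Omega K(Y)p^2\Big]\!\!\Big]+\frac\epsilon{30}\int_\Omega|\nabla\beta|^2.\tag{18}$$

*Step 3: the long-range part of the stray field.* Let $D$ be the difference between $V$ and its counterpart for $m_*$. It is supported in $\overline\Omega$, and
$$[\![\,\|U\|^2_{\dot H^{1/2}}]\!]=\|D\|^2_{\dot H^{1/2}}+2\int D\sigma.$$
We split the kernel $|z|^{-3}$ into $(|z|^2+2)^{-3/2}$ and
$$J(z)=|z|^{-3}-(|z|^2+2)^{-3/2}>0.$$
Let $Q$ be the quadratic form obtained by replacing $|z|^{-3}$ with $J$ in Section 1.4. The other part has the Fourier symbol $(1-e^{-\sqrt2|k|})/\sqrt2\le1/\sqrt2$. Hence
$$\|D\|^2_{\dot H^{1/2}}\le Q(D)+\frac1{\sqrt2}\int D^2.$$

On functions of $x_1$, the operator belonging to the right-hand side is $\Lambda$ plus convolution with $\frac1{\pi(x_1^2+2)}$. It maps $F$ to $j*H_+$, where
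$$j(s)=\frac1{\pi s}+\frac1{\pi\sqrt2}\arctan\frac s{\sqrt2}.$$
Set $G_0=v\sin\phi_*-j*H_+$. This function is odd. It is also nondecreasing in $[-1,1]$, because Lemma 6 gives
$$G_0'=G'-H_+*\frac1{\pi(x^2+2)}\ge\frac\mu2-\frac\mu2=0.$$
Expanding the quadratic form, we obtain
$$-\frac12[\![\,\|U\|^2_{\dot H^{1/2}}]\!]\ge-\frac12\Big[\!\!\Big[Q(V)+\frac1{\sqrt2}\int_\Omega V^2\Big]\!\!\Big]-\int_\Omega D\,(G_0+\phi_-'\sin\phi_*).\tag{19}$$

*Step 4: the flux through the leaves.* Let $C(y,x_1)=\cos(\phi_+(y)+\phi_-(x_1))$. Then $C(y,x_1)\ge g(y)$, and Lemma 9 gives
$$\nabla Y\cdot m=p\,C(Y,x_1)\ge C(Y,x_1)\,\partial_1Y+g(Y)(p-\partial_1Y).$$
Define $\chi_y=1_{\{Y>y\}}-1_{\{x_1>y\}}$, so that $D=\int H_+(y)\chi_y\,dy$. We integrate by parts in $x_1$. The second bracket in (17) and the last term in (19) then add up to at least
$$\Big[\!\!\Big[\int_\Omega(H_+g)(Y)\,p\Big]\!\!\Big]-\int_{-1}^1H_+(y)\int_\Omega\chi_y\,\Xi(y,x_1)\,dx\,dy,$$
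where
$$\Xi(y,x_1)=G_0(x_1)+\phi_-'(x_1)\big(\sin\phi_*(x_1)-\sin(\phi_+(y)+\phi_-(x_1))\big).$$
Both angles lie in $[-\frac\pi2,\frac\pi2]$. So $\Xi(y,x_1)-G_0(y)$ has the sign of $x_1-y$, whereas $\chi_y$ has the opposite sign. We may therefore replace $\Xi$ by $G_0(y)$. This gives the lower bound
$$\Big[\!\!\Big[\int_\Omega\big((H_+g)(Y)\,p+W(Y)\big)\Big]\!\!\Big],\qquad W(y)=\frac\epsilon2v_1^2+\int_y^1H_+G_0\ge\frac\epsilon2v_1^2.\tag{20}$$

*Step 5: the short-range part.* For $-1<a<b<1$, let $N_{ab}(z)$ be the area of $\{x: Y(x)<a,\ Y(x+z)>b\}$. Then
$$\frac12Q(V)=\iint_{a<b}H_+(a)H_+(b)\,\frac1{2\pi}\int_{\mathbb R^2}J(z)N_{ab}(z)\,dz\,da\,db.$$
With $s=b-a$, we claim that
$$N_{ab}(z)\le\int_{\{a<Y<b\}}\Big(\frac{z\cdot\nabla Y}s-1\Big)_+dx,$$
with equality for $m_*$.

Indeed, parametrise a line by $x+\tau z$. If $Y<a$ at $\tau$ and $Y>b$ at $\tau+1$, then $(\tau,\tau+1)$ contains an interval $I$ on which $Y$ passes from $a$ to $b$ while staying in $(a,b)$. These intervals are disjoint. A given one is contained in $(\tau,\tau+1)$ for a set of $\tau$ of measure
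$$(1-|I|)_+\le\int_I\Big(\frac{z\cdot\nabla Y}s-1\Big)_+d\tau.$$
Integration over parallel lines proves the claim.

Next we integrate over $z$, using $\frac1{2\pi}\int J\,dz_2=\frac1{\pi z_1^2}-\frac1{\pi(z_1^2+2)}$. This gives
$$\frac1{2\pi}\int J(z)\Big(\frac{z\cdot\nabla Y}s-1\Big)_+dz=\frac psM\Big(\frac sp\Big)+\frac1{2\sqrt2},$$
where
$$M(s)=\frac1\pi\Big(\log\frac{\sqrt{s^2+2}}s-1-\frac s{\sqrt2}\arctan\frac s{\sqrt2}\Big),\qquad M'=-j.$$
For $p=0$, we take the limit of the expression.

Finally, $F(1)^2-F(y)^2=\iint_{a<y<b}H_+(a)H_+(b)$. So the constant $\frac1{2\sqrt2}$ cancels against the term $V^2$ in (19), and we obtain
$$\frac12\Big[\!\!\Big[Q(V)+\frac1{\sqrt2}\int_\Omega V^2\Big]\!\!\Big]\le\Big[\!\!\Big[\int_\Omega\iint_{a<Y<b}H_+(a)H_+(b)\,\frac psM\Big(\frac sp\Big)\,da\,db\,dx\Big]\!\!\Big].\tag{21}$$

*Step 6: combine the estimates.* We have $K'=-H_+(G_0+j*H_+)$, and $j$ is odd. Hence
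$$K(y)=W(y)+\iint_{a<y<b}H_+(a)H_+(b)\,j(s)\,da\,db.$$
Inequalities (17)–(21) now give
$$[\![E_\epsilon]\!]\ge\frac\epsilon{30}\int_\Omega|\nabla\beta|^2+\Big[\!\!\Big[\int_\Omega\mathcal L(Y,p)\Big]\!\!\Big],$$
where
$$\mathcal L(y,p)=W(y)(p^2+1)+p\,(H_+g)(y)+p\iint_{a<y<b}\frac{H_+(a)H_+(b)}s\Big(s\,j(s)\,p-M\Big(\frac sp\Big)\Big)\,da\,db.$$

The last factor in the integrand has the derivative $\frac1s\big(s^2j(s)-(s/p)^2j(s/p)\big)$ with respect to $p$. As $s^2j(s)$ is increasing, this factor is minimal at $p=1$. Its value there is
$$\frac1\pi\Big(2+\sqrt2\,s\arctan\frac s{\sqrt2}-\log\frac{\sqrt{s^2+2}}s\Big)\ge-\frac1\pi\log\frac rs.$$
By Proposition 8, therefore,
$$\mathcal L(y,p)\ge p\,\mathcal L(y,1)+W(y)(p-1)^2,\qquad\mathcal L(y,1)\ge2W(y)+(H_+g)(y)-\lambda(y)\ge\epsilon v_1^2.$$
The value of $\int_\Omega\mathcal L(Y,p)$ at $m_*$ equals $\int_\Omega\mathcal L(Y,1)\,\partial_1Y$. Since $p\ge\partial_1Y$, we conclude that
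$$\Big[\!\!\Big[\int_\Omega\mathcal L(Y,p)\Big]\!\!\Big]\ge\frac{\epsilon v_1^2}2\int_\Omega\big((p-1)^2+2(p-\partial_1Y)\big)=\frac{\epsilon v_1^2}2\int_\Omega|\nabla Y-e_1|^2.\qquad∎$$

### 3.3 Proofs of the main results

*Proof of Theorem 1.* Among the liftings satisfying (16), those covered by Proposition 10 are dense in $H^1(\Omega)$, and $E_\epsilon$ is continuous in this topology. So it suffices to prove the following two inequalities for them.

Suppose first that $\Delta=n=0$. Then
$$\phi-\phi_*=\beta+\phi_+(Y)-\phi_+(x_1).$$
The function $v=\phi_+'$ is Lipschitz continuous, and $Y-x_1$ vanishes on $\partial\Omega$. Poincaré's inequality in $x_1$ therefore gives
$$\|\nabla(\phi-\phi_*)\|_{L^2}\le\|\nabla\beta\|_{L^2}+C\|\nabla Y-e_1\|_{L^2},$$
with $C$ independent of $L$. Together with Proposition 10, this proves statement 3.

In all other cases, $\beta$ increases by $2\Delta+2\pi n>0$ across the strip. Hence
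$$E_\epsilon(m)\ge E_\epsilon(m_*)+\frac{\epsilon L}{60}(2\Delta+2\pi n)^2,$$
and $m$ is not a minimiser.

The reflection used in (16) leads to $\Delta=n=0$ only if $\alpha=\frac\pi2$. In this case it produces the second minimiser. Statements 1 and 2 follow. ∎

*Proof of Corollary 2.* In the one-dimensional model, the energy depends on $m_1$ only, so the sign of $m_2$ may be changed at any point where $m_1=1$. As $m_{*1}(0)=1$, Theorem 1 shows that $L^{-1}\min_{\mathcal M}E_\epsilon$ is the infimum of the one-dimensional energy subject to $m_1(0)=1$ and $m_1(\pm1)=\cos\alpha$. This quantity does not depend on $L$.

By the main result of [10], restated as Theorem 1 in [11], the infimum subject to $m_1(a)=1$ equals
$$\frac{\pi\gamma^2}{2\log\frac1\delta}+\frac{e(1)-\frac\pi2\gamma^2\log(2-2a^2)}{(\log\delta)^2}+o\left(\frac1{(\log\delta)^2}\right).$$
We take $a=0$. ∎
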